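\documentclass[a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=80pt]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\FO}{\mathbb{F}O}
\newcommand{\LFO}{\mathcal{L}\mathbb{F}O}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\ox}{\otimes}
\newcommand{\bx}{\boxtimes}
\newcommand{\ol}{\overline}
\newcommand{\tTheta}{\widetilde{\Theta}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}

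\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Positive $1$-Bounded Entropy]{Unimodular Free Orthogonal Quantum Groups Have Finite Positive $1$-Bounded Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Brannan--Vergnioux and Elzinga, the von Neumann algebras of the unimodular free orthogonal quantum groups are strongly $1$-bounded, which means that their $1$-bounded entropy is finite. We prove that this entropy is strictly positive in every dimension $N\geq 3$. This answers the question whether a tracial von Neumann algebra can have finite non-zero $1$-bounded entropy, and it shows that these factors have trivial fundamental group. The proof moves the canonical generators inside a free product along a free stochastic flow, whose covariance is adjusted so as to cancel the error in the defining relations.
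\end{abstract}

\maketitle

\section{Introduction}

Van Daele and Wang \cite{VDW96} associated a free orthogonal quantum group $\FO(Q)$ to each $Q\in\mathrm{GL}_N(\C)$ with $Q\ol{Q}\in\C I_N$. Up to isomorphism, the unimodular ones are $\FO_N=\FO(I_N)$ and, for even $N$, the symplectic version $\FO^J_N$ \cite[Section 9.1]{B17}. For $N\geq3$ their von Neumann algebras are II$_1$ factors \cite{VV07} that resemble the free group factors in many ways. They are nevertheless strongly $1$-bounded in the sense of Jung \cite{J07}. This was proved by Brannan and Vergnioux \cite{BV18} for $\FO_N$ and by Elzinga \cite{E20} for $\FO^J_N$. Brannan, Elzinga, Harris, and Yamashita \cite{BEHY} then extended it to quantum automorphism groups of C$^*$-algebras of square dimension.

Hayes \cite{H18} refined strong $1$-boundedness to a numerical invariant, the \emph{$1$-bounded entropy} $h$. The theorems above say that $h<\infty$, whereas $h=\infty$ for the free group factors, which according to \cite{OAI} are all isomorphic. For many strongly $1$-bounded factors, such as those with a Cartan subalgebra or property Gamma, one has the stronger conclusion $h\leq0$. Hayes, Jekel, and Kunnawalkam Elayavalli \cite[Section 1.1]{HJKE} record that no tracial von Neumann algebra was known to satisfy $0<h<\infty$. We show that the free orthogonal quantum group factors do.

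\begin{thm*}[See Theorem \ref{thm:MR}]
If $N\geq3$ and $\FO(Q)$ is unimodular, then
\[ 0<h(\LFO(Q))<\infty . \]
\end{thm*}

\begin{cor*}[See Corollary \ref{cor:MR}]
These factors have trivial fundamental group, and $h$ takes every value in $(0,\infty)$ on their amplifications. The same holds for the factors of the quantum permutation groups $S^+_{N^2}$, $N\geq3$.
\end{cor*}

The upper bound is the theorem of \cite{BV18,E20}, and the lower bound is new. The range of $N$ is optimal, since for $N=2$ the algebras are amenable. We do not determine the value of $h$ or its growth in $N$, so we do not decide whether different $N$ give isomorphic factors.

The upper bound comes from the fact that the linearised defining relations have no $L^2$-solutions apart from inner ones. They do have approximate solutions, because Vergnioux's edge-reversing operator contains a shift \cite{Ve05,Ve12}. We use these approximate solutions as the noise of a free stochastic flow that starts at the canonical generators.

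There are two difficulties. First, the flow leaves the solution set, so the noise must be constructed at approximate solutions, say with error $r$, and must add a new error of size only $O(r)$. Second, the error that builds up cannot be removed by a Newton step, as the linearisation has no bounded inverse. We remove it with the It\^o term instead. We tilt the covariance of the noise so that this term damps the error at a rate $\log^2(1/r)$. The error then reaches zero in finite time, and the flow ends at an exact solution. Evaluating it on random matrices gives exponentially many inequivalent microstates.

Several ingredients have precedents. Cancelling an error by the quadratic effect of a perturbation is the principle behind Nash's iteration \cite{N54}. Shlyakhtenko \cite{S09} used free stochastic equations to bound free entropy dimension from below, and our martingale inequality adapts one of Biane and Speicher \cite{BS98}. The computations in Section \ref{sec:waves} are approximate versions of computations in Jones's annular Temperley--Lieb category \cite{Jo01}. The final counting argument combines a spectral gap estimate as in \cite[Proposition A.16]{H18} with concentration of measure as in \cite{HJNS}.

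Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:approx} develops a calculus for approximate solutions, and Section \ref{sec:waves} constructs the tilt. The flow is built in Section \ref{sec:flow}, and the main result is proved in Section \ref{sec:MR}.

\section{Preliminaries}\label{sec:prelim}

Fix $N\geq3$. The letter $C$ and the constants in $O(\cdot)$ depend only on $N$, and $O(\cdot)$ refers to the operator norm unless stated otherwise. An \emph{operator $K\to K'$ over} an algebra $\mathcal A$ is an element $x\in B(K,K')\ox\mathcal A$, with $K,K'$ finite dimensional. We write $x^t$ for its transpose, $\ol x$ for its entrywise adjoint, and $x\bx x'=x_{13}x'_{23}$. The trace $\Tr$ and the normalised trace $\tr$ act on the matrix leg only, so they take values in $\mathcal A$. States on $\mathcal A$ are applied entrywise. We put $\re x=(x+x^*)/2$ and
\[ \|x\|_{\tr}=\|\tr(x^*x)\|^{1/2}\leq\|x\| . \]

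\subsection{Free Orthogonal Quantum Groups}

The Hopf $*$-algebra of $\FO_N$ is universally generated by the entries of a unitary $N\times N$ matrix $u=\ol u$, with $\Delta(u_{ij})=\sum_k u_{ik}\ox u_{kj}$. Its Haar state $\tau$ is a trace, and $\cM=\LFO_N$ is the GNS closure. The character $\chi=\Tr u$ is a standard semicircular element, for $\FO_N$ as well as for $\FO_N^J$ \cite{B96}.

\subsection{Corepresentations}

We recall the description from \cite{B96}. Let $X=\C^N$ with standard basis $(e_a)$, and $\omega=\sum_ae_a\ox e_a$. The Jones--Wenzl projection $p_n$ projects onto the common kernel $X_n\subset X^{\ox n}$ of the maps $1\ox\omega^*\ox1$. The restrictions $u^{(n)}$ of $u^{\bx n}$ to $X_n$ are the irreducible corepresentations. Put
\[ d_n=\dim X_n,\qquad c_n=d_{n-1}/d_n,\qquad \theta_n=\sqrt{c_nc_{n+1}},\qquad q+q^{-1}=N,\quad 0<q<0.382 , \]
with $d_{-1}=0$. Then $c_{n+1}=(N-c_n)^{-1}$, the $c_n$ increase to $q$, and $q-c_n=O(q^{2n})$. The partial trace of $p_n$ over its first $k$ legs is $(d_n/d_{n-k})p_{n-k}$.

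By Wenzl's recursion, $X_n\ox X$ is the orthogonal sum of the ranges of two isometric intertwiners $v^\pm\colon X_{n\pm1}\to X_n\ox X$. Here $v^+$ is the inclusion and $v^-=\sqrt{c_n}\,(p_n\ox1)(1\ox\omega)$. We write $v^{+-}=(v^+\ox1)v^-$, and similarly for the other pairs of signs. On $X_n$ one has
\begin{equation}\label{eq:cup}
1\ox\omega=c_{n+1}^{-1/2}\,v^{+-}+c_n^{1/2}\,v^{-+}.
\end{equation}
For $\eta\in X_n$ let $R_a\eta=p_{n+1}(\eta\ox e_a)$ and $L_a\eta=p_{n+1}(e_a\ox\eta)$. Then $(1\ox e_a^*)v^+=R_a^*$ and $(1\ox e_a^*)v^-=\sqrt{c_n}R_a$. This and its mirror image give
\begin{equation}\label{eq:RR}
R_a^*R_b=\delta_{ab}-c_nR_aR_b^*,\qquad L_a^*L_b=\delta_{ab}-c_nL_aL_b^*\qquad\text{on }X_n .
\end{equation}

\subsection{$1$-Bounded Entropy}

Let $x$ be a finite self-adjoint tuple generating a diffuse tracial von Neumann algebra $\cN$, and fix $R>\max_i\|x_i\|$. For a weak$^*$ neighbourhood $\mathcal O$ of the law of $x$, let $\Gamma_k(\mathcal O)$ be the set of tuples of self-adjoint $k\times k$ matrices of norm at most $R$ with law in $\mathcal O$. Let $K_\varepsilon(\Gamma_k(\mathcal O))$ be the least number of unitary conjugation orbits whose $\varepsilon$-neighbourhoods cover this set, in the normalised $2$-norm. Then
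\[ h(\cN)=\sup_{\varepsilon>0}\,\inf_{\mathcal O}\,\limsup_{k\to\infty}k^{-2}\log K_\varepsilon(\Gamma_k(\mathcal O)) \]
does not depend on $x$ or $R$ \cite{H18}. We use the following facts.
\begin{enumerate}[(H1)]
\item $\cN$ is strongly $1$-bounded if and only if $h(\cN)<\infty$ \cite[Proposition A.16]{H18}.
\item If $\cN$ is a II$_1$ factor and $t>0$, then $h(\cN^t)=t^{-2}h(\cN)$ \cite[Proposition 1.3]{HJKE}.
\item If $\cN_0\subset\cN$ is diffuse and regular, then $h(\cN)\leq h(\cN_0)$ \cite[Theorem 3.8]{H18}.
\end{enumerate}

\begin{lem}\label{lem:cross}
Let $\cN_1,\cN_2$ be II$_1$ factors. Suppose that $M_k(\cN_2)$ arises from $\cN_1$ by finitely many crossed products with trace-preserving actions of finite abelian groups. Then $0<h(\cN_1)<\infty$ if and only if $0<h(\cN_2)<\infty$.
\end{lem}

\begin{proof}
By (H2) and (H3), $h(\cN_2)\leq k^2h(\cN_1)$. By Takesaki duality, crossing with the dual actions in reverse order leads from $M_k(\cN_2)$ to a matrix algebra over $\cN_1$. This gives a bound in the other direction.
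\end{proof}

\section{Approximate Solutions}\label{sec:approx}

\subsection{Symmetries}

Let $\cZ$ be generated by $N^2$ free circular Brownian motions $Z^\nu_t$, $\nu\in\{1,\dots,N\}^2$, viewed as a matrix $Z_t$. Put $\cP=\cM*\cZ$, with trace $\tau$, and let $\cP_t$ be generated by $\cM$ and the $Z_s$ with $s\leq t$.

The maps $\Delta$ on $\cM$ and $z\mapsto1\ox z$ on $\cZ$ combine to a coaction $\alpha\colon\cP\to\cM\,\bar\ox\,\cP$ with $(\iota\ox\tau)\alpha=\tau(\cdot)1$. One checks this on alternating products of centred elements of $\cZ$ and coefficients of the $u^{(n)}$, $n\geq1$. Let $\cB$ be the fixed point algebra of $\alpha$. An operator $x\colon K\to X_n$ over $\cP$ is \emph{equivariant} if $(\iota\ox\alpha)x=u^{(n)}_{12}x_{13}$. If $x$ and $x'$ are equivariant with targets $X_n$ and $X_{n'}$, then $x^*x'$ has entries in $\cB$ when $n=n'$, and Schur's lemma gives
\begin{equation}\label{eq:schur}
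\tau(x'_{I'J'}\,a\,x_{IJ}^*)=\delta_{nn'}\delta_{II'}\,d_n^{-1}\,\tau\bigl(a\,(x^*x')_{JJ'}\bigr)\qquad(a\in\cB).
\end{equation}

The group $O(N)$ acts on $\cP$ by $\beta_g(u)=ug$ and $\beta_g(Z_t)=g^tZ_tg$, and this action commutes with $\alpha$. Let $O(N)$ act diagonally on tensor powers of $X$. We call an equivariant operator \emph{covariant} if $\beta_g(x)=xg$, and an operator over $\cB$ covariant if $\beta_g(x)=g^{-1}xg$. Products, functional calculus, $\bx$, partial traces and composition with Temperley--Lieb maps preserve covariance. For this reason, the corrections constructed below from a covariant matrix will be covariant.

\begin{dfn}
A matrix $w\in M_N(\cP)$ is \emph{admissible} if it is equivariant and covariant and $w=\ol w$. Its \emph{defect} is $y=w^*w-1\in M_N(\cB)$.
\end{dfn}

Until the end of Section \ref{ssec:control}, we fix a sufficiently small $r>0$ and an admissible $w\in M_N(\cP_t)$ with $\|y\|\leq r$. All our constructions stay inside $\cP_t$. We set
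\[ n_0=\lceil1/r\rceil,\qquad\gamma=\log^2(1/r),\qquad m=\lceil\gamma^2\rceil . \]
Since $\cP$ is finite, $U=w(1+y)^{-1/2}$ is an equivariant unitary, and both $U$ and $\ol U$ equal $w+O(r)$. For an operator $\xi\colon K\to K'$ over $\cB$, let
\[ \rho(\xi)=U_{23}^*\,\xi_{13}\,U_{23}\colon K\ox X\to K'\ox X . \]
This is again an operator over $\cB$, and $\rho$ preserves products and adjoints.

\subsection{Block Relations}

Let $\sA$ be one of the three maps $x\mapsto x\bx U$, $\rho$, and $x\mapsto x\ox1$. For $x\colon X_n\to X_{n'}$ we name the blocks of $\sA(x)$ as follows:
\[ \begin{pmatrix}\sS x&\sF x\\ \sG x&\sT x\end{pmatrix}=\begin{pmatrix}v^{+*}\\ v^{-*}\end{pmatrix}\sA(x)\begin{pmatrix}v^+&v^-\end{pmatrix}. \]
All four maps are contractions.

\begin{lem}\label{lem:blocks}
On operators $X_n\to X_{n'}$ the relations
\begin{align*}
\sF\sS&=-\theta_n\sS\sF, & \sT\sS+\theta_n\sG\sF&=\sqrt{c_{n+1}/c_{n'+1}},\\
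\sT\sG&=-\theta_n\sG\sT, & \sF\sG+\theta_n\sS\sT&=\sqrt{c_{n+1}c_{n'}}
\end{align*}
hold up to $O(r)$, and so do the relations obtained by exchanging $\sF\leftrightarrow\sG$ and $n\leftrightarrow n'$. For $\sA(x)=x\ox1$ they hold exactly.
\end{lem}

\begin{proof}
Since $UU^t$ and $U^tU$ are $1+O(r)$, we have $(U\bx U)\omega=\omega+O(r)$ and $\omega^*(U\bx U)=\omega^*+O(r)$. Hence $\sA^2(x)(1\ox\omega)=(1\ox\omega)x+O(r\|x\|)$. Insert \eqref{eq:cup} on both sides and multiply on the left by the adjoints of $v^{++},v^{--},v^{+-},v^{-+}$. This gives the four relations. The exchanged ones come in the same way from $(1\ox\omega^*)\sA^2(x)=x(1\ox\omega^*)+O(r\|x\|)$.
\end{proof}

For $n,n'\geq n_0/3$ we may replace each $c_j$ by $q$. Up to $O(r)$ we then get the relations of $SU_{-q}(2)$:
\begin{equation}\label{eq:suq}
\begin{gathered}
\sF\sS=-q\sS\sF,\qquad\sG\sS=-q\sS\sG,\qquad\sT\sF=-q\sF\sT,\\
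\sG\sF=q(1-\sS\sT),\qquad\sT\sS=1-q^2+q^2\sS\sT .
\end{gathered}
\end{equation}
Iterating the last one gives, up to $O(kr)$,
\begin{equation}\label{eq:TSk}
\sT\sS^k=(1-q^{2k})\sS^{k-1}+q^{2k}\sS^k\sT .
\end{equation}

We also need the mirror image of the exact case, namely the blocks of $1\ox x$ with respect to $X\ox X_n=X_{n+1}\oplus X_{n-1}$. We write $\sI,\sF',\sJ$ for the analogues of $\sS,\sF,\sT$. Thus $\sI x=\sum_aL_axL_a^*$ and $\sJ x=\sqrt{c_nc_{n'}}\sum_aL_a^*xL_a$, and Lemma \ref{lem:blocks} gives
\begin{equation}\label{eq:inner}
\sJ\sF'=-\theta_{n'}\sF'\sJ,\qquad\sJ\sI=\sqrt{c_{n+1}c_{n'+1}}\,(N-c_n-c_{n'})+\theta_n\theta_{n'}\,\sI\sJ .
\end{equation}
The two coefficients in the second formula are non-negative and have sum at most $1$, with equality if $n=n'$. Indeed, after squaring, this inequality reads $(N-c_n-c_{n'})(\sqrt{c_n}-\sqrt{c_{n'}})^2\geq0$. By induction on $l$ we obtain
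\begin{equation}\label{eq:JI}
\|\sJ^{l+1}\sI x\|\leq\|\sJ^lx\| .
\end{equation}

Define equivariant contractions $\Omega_n=p_nU^{\bx n}p_n$ on $X_n$. Define scalar contractions $s_n^\nu\colon X_{n-2}\to X_n$ by $s^\nu_n\eta=p_n(e_\nu\ox\eta)$, where $(e_\nu)$ is the standard basis of $X\ox X$.

\begin{lem}\label{lem:Omega}
\begin{enumerate}[(i)]
\item $\Omega_n\bx U=\sum_\pm v^\pm\Omega_{n\pm1}v^{\pm*}+O(r)$ and $s^\nu_n\ox1=\sum_\pm v^\pm s^\nu_{n\pm1}v^{\pm*}+O(q^n)$.
\item $\Omega_n^*\Omega_n$ and $\Omega_n\Omega_n^*$ are $1+O(nr^2)$.
\item $[\rho^n(a),p_n]=O(\sqrt n\,r\|a\|)$ for $a\in\cB$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\sA(x)=x\bx U$, so that $\Omega_{n+1}=\sS\Omega_n$ and $\sF\Omega_0=\sG\Omega_0=0$. By Lemma \ref{lem:blocks}, $\|\sF\Omega_{n+1}\|\leq q\|\sF\Omega_n\|+Cr$, and likewise for $\sG$. So $\sF\Omega_n$ and $\sG\Omega_n$ are $O(r)$ uniformly in $n$. The relation for $\sT\sS$ now gives $\sT\Omega_{n+1}=\Omega_n+O(r)$. The same argument with the exact relations applies to $s^\nu_{n+1}=\sS s^\nu_n$. This proves (i). Part (ii) follows by induction from
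\begin{align*}
\Omega_{n+1}^*\Omega_{n+1}&=v^{+*}\rho(\Omega_n^*\Omega_n)v^+-(\sG\Omega_n)^*(\sG\Omega_n),\\
\Omega_{n+1}\Omega_{n+1}^*&=v^{+*}(\Omega_n\Omega_n^*\ox1)v^+-(\sF\Omega_n)(\sF\Omega_n)^* .
\end{align*}
By (ii), the unitary $U^{\bx n}$ commutes with $p_n$ up to $O(\sqrt n\,r)$. This gives (iii), because $\rho^n(a)=(U^{\bx n})^*aU^{\bx n}$.
\end{proof}

\subsection{The Rotation}

For $b\in M_N(\cB)$ put $\Theta b=(\ol Ub)^tU$ and $\tTheta b=\Theta(b^*)^*=U^*(bU^t)^t$. In coordinates,
\[ (\Theta b)_{a'd}=\sum_a\rho(b_{aa'})_{ad},\qquad(\tTheta b)_{da}=\sum_{a'}\rho(b_{aa'})_{da'} . \]
The map $\Theta$ plays the role of the edge-reversing operator. The linearisation of the defect at $w$ is $2\re(1+\Theta)$, up to $O(r)$.

The formulas show that $\Theta\tTheta$ and $\tTheta\Theta$ are $1+O(r)$ and that $\Tr\Theta b=\Tr\tTheta b$. Transposition has completely bounded norm $N$, so $\sigma=\Theta+\tTheta$ satisfies $\|\sigma\|\leq2N(1+Cr)$. It also follows that $\Theta$ and $\tTheta$ are bounded by $C$ for the norm
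\[ |b|=\|b\|+r^{-1}\|\Tr b\|+r^{-1}\|\Tr\Theta b\| . \]

\begin{lem}\label{lem:bianchi}
The matrix $b_0=(y-\Theta y)/2r$ satisfies $|b_0|\leq C$.
\end{lem}

\begin{proof}
We have $\Tr\Theta y=\Tr(\ol UyU^t)=\Tr(UyU^*)+O(r^2)$. As $w=\ol w$,
\[ \Tr(UyU^*)=\Tr(ww^*-1)=\sum_{i,j}w_{ij}^2-N=\Tr y . \]
Moreover $\Tr\Theta^2y=\Tr\tTheta\Theta y=\Tr y+O(r^2)$. So $\Tr b_0$ and $\Tr\Theta b_0$ are $O(r)$.
\end{proof}

\section{Almost Invariant Waves}\label{sec:waves}

In this section $\sS,\sF,\sG,\sT$ are the blocks of $\rho$. A \emph{family of degree $k$} is a sequence of operators $\xi_n\colon X_{n-k}\to X_n$ over $\cB$. The blocks act on families, with the output always indexed by its target. All estimates are uniform in $n\geq n_0/2$. We apply only $O(m)$ blocks in succession, so \eqref{eq:suq} is available throughout. The symbol $\approx$ denotes equality up to $O(m^Cr)$, an error which is smaller than $m^{-2}$.

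\subsection{Local Families}

For $b\in M_N(\cB)$ we define families of degree $0$ and $2$ by
\[ x[b]=\sum_{a,a'}R_ab_{aa'}R_{a'}^*=p_n(1\ox b)p_n,\qquad x^+[b]=\sum_{a,a'}R_aR_{a'}b_{aa'} . \]

\begin{lem}\label{lem:local}
Up to $O(r|b|)$,
\[ \sT x[b]=-q^2x[\sigma b]-q^4\sS x[b],\qquad\sF x[b]=\sqrt q\,\bigl(x^+[\tTheta b]-q\sS x^+[b]\bigr). \]
\end{lem}

\begin{proof}
We have $\sS\xi=\sum R_d\rho(\xi)_{dd'}R_{d'}^*$. Replacing each $c_j$ by $q$, we also have $\sT\xi=q\sum R_d^*\rho(\xi)_{dd'}R_{d'}$ and $\sF\xi=\sqrt q\sum R_d\rho(\xi)_{dd'}R_{d'}$. By \eqref{eq:RR},
\begin{align*}
\sT x[b]&=q\sum(\delta_{da}-qR_dR_a^*)\,\rho(b_{aa'})_{dd'}\,(\delta_{a'd'}-qR_{a'}R_{d'}^*)\\
&=q\Tr\Theta b-q^2x[\Theta b]-q^2x[\tTheta b]+q^3\sS\Bigl(\sum R_a^*R_{a'}b_{aa'}\Bigr).
\end{align*}
The last sum is $\Tr b-qx[b]$, and both traces are $O(r|b|)$. The second formula follows by expanding $\sqrt q\sum R_dR_a\,\rho(b_{aa'})_{dd'}(\delta_{a'd'}-qR_{a'}R_{d'}^*)$.
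\end{proof}

For a family of degree $0$, the normalised partial trace onto the last leg is
\[ \Phi(\xi_n)=\sJ^{n-1}\xi_n\in M_N(\cB),\qquad\Phi(\xi_n)_{aa'}=\frac N{d_n}\Tr(R_a^*\xi_nR_{a'}). \]
For any family we put $\Av\xi=m^{-1}\sum_{j<m}\sS^j\xi$.

\begin{lem}\label{lem:mix}
Let $|b|\leq C$, and let $\xi$ be $x[b]$ or $\sF x^+[b]$. Then $\|\Av\xi\|_{\tr}\leq Cm^{-1/2}$. Moreover, for $j\leq m$,
\[ \|\Phi(\sS^jx[b])\|\leq C(0.95^j+m^{-2}). \]
\end{lem}

\begin{proof}
Put $\hat b=\sum e_{a'}\ox e_a\,b_{aa'}$ and $\check b=(1\ox\rho(\hat b))\omega$. In the two cases, let respectively
\[ \zeta_j=\zeta_j[b]=p_{j+1}\rho^j(b)p_{j+1},\qquad\zeta_j=\sqrt q\,p_{j+4}\rho^j(\check b)p_j . \]
Then $(\sS^j\xi)_n\approx\sI^i\zeta_j$, where $i+j$ is $n-1$ in the first case and $n-4$ in the second. We claim that
\begin{equation}\label{eq:decay}
\|\sJ^l\zeta_j\|\leq C(0.95^l+m^{-2})\qquad(l\leq j\leq m).
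\end{equation}

In the second case, $\rho^j(\check b)=(1\ox\rho^{j+1}(\hat b))(\omega\ox1)$. So Lemma \ref{lem:Omega}(iii) gives
\[ \zeta_j\approx\sqrt{q/c_{j+1}}\;\sF'\bigl(p_{j+3}\rho^{j+1}(\hat b)p_{j+1}\bigr). \]
By \eqref{eq:inner} we have $\|\sJ^l\sF'\|\leq q^l$, and the claim follows.

In the first case put $\rho_j(e)=p_j\rho^j(e)p_j$ for $e\in\cB$, so that $\zeta_j[b]=\sum L_a\rho_j(b_{aa'})L_{a'}^*$. By Lemma \ref{lem:Omega}(iii), up to $O(mr\|e\|)$,
\begin{equation}\label{eq:slide}
\rho_j(e)L_a=\sum_dL_d\,\rho_{j-1}(\rho(e)_{da}),\qquad L_a^*\rho_j(e)=\sum_d\rho_{j-1}(\rho(e)_{ad})L_d^* .
\end{equation}
By \eqref{eq:RR}, $c_{j+1}^{-1}\sJ\zeta_j[b]$ equals
\[ \rho_j(\Tr b)-c_j\sum\rho_j(b_{aa'})L_{a'}L_a^*-c_j\sum L_{a'}L_a^*\rho_j(b_{aa'})+c_j^2\,\sI\Bigl(\sum L_a^*\rho_j(b_{aa'})L_{a'}\Bigr). \]
We evaluate the three sums up to $O(mr|b|)$. By \eqref{eq:slide}, the first two are $\zeta_{j-1}[\tTheta b]$ and $\zeta_{j-1}[\Theta b]$. Applying \eqref{eq:slide}, \eqref{eq:RR} and \eqref{eq:slide} again, the third is $\rho_{j-1}(\Tr\tTheta b)-c_{j-1}\zeta_{j-2}[\Theta\tTheta b]$. Hence for $j\geq2$
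\[ \sJ\zeta_j[b]=-c_{j+1}c_j\,\zeta_{j-1}[\sigma b]-c_{j+1}c_j^2c_{j-1}\,\sI\zeta_{j-2}[b]+O(mr|b|). \]
Let $a_l(b)=\max_{l\leq j\leq m}\|\sJ^l\zeta_j[b]\|$. Using \eqref{eq:JI}, we get for $l\geq 2$
\[ a_l(b)\leq q^2a_{l-1}(\sigma b)+q^4a_{l-2}(b)+Cmr|b| . \]
Since $N\geq3$, we have $2Nq^2=2q+2q^3<0.876$ and $q^4<0.022$. Induction therefore gives
\[ a_l(b)\leq2\cdot0.95^l\,\|b\|+C^lmr|b| . \]
This proves \eqref{eq:decay} for $l\leq\lceil40\log m\rceil$. At that value $0.95^l\leq m^{-2}$, so \eqref{eq:decay} follows for larger $l$ because $\sJ$ is a contraction.

For $\zeta'\colon X_k\to X_{k'}$ with $k\leq k'$ we have $\tr((\sI\zeta)^*\zeta')=\sqrt{c_k/c_{k'}}\,\tr(\zeta^*\sJ\zeta')$, and the square root is at most $1$. Together with \eqref{eq:JI} this gives
\[ \bigl\|\tr\bigl((\sI^{i+l}\zeta_{j-l})^*\,\sI^i\zeta_j\bigr)\bigr\|\leq\|\zeta_{j-l}\|\,\|\sJ^{i+l}\sI^i\zeta_j\|\leq C\|\sJ^l\zeta_j\| . \]
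Summing over $j$ and $l$ gives $\|m\Av\xi\|_{\tr}^2\leq Cm$. Finally, $\Phi(\sS^jx[b])=\sJ^{n-1}\sI^{n-1-j}\zeta_j$ has norm at most $\|\sJ^j\zeta_j\|$, by \eqref{eq:JI}.
\end{proof}

\begin{lem}\label{lem:density}
There are real polynomials $\kappa_l$, depending only on $N$, such that for each fixed $l$
\[ \Phi(\sS^lx[b])=\kappa_l(\sigma)b+O_l(r|b|). \]
The polynomial $\kappa_0$ is a positive constant, and $\sum_{l\geq1}|\kappa_l(-2)|\leq\kappa_0/2$.
\end{lem}

\begin{proof}
We have $\Phi(x[b])=\sJ^{n-1}\sI^{n-1}b$. If $\Tr b=0$, then $\sJ b=0$, and \eqref{eq:inner} gives $\sJ\sI^kb=(1-\theta_1^2\cdots\theta_k^2)\sI^{k-1}b$. The trace part of a general $b$ is $O(r|b|)$. So the case $l=0$ holds with $\kappa_0=\prod_{k\geq1}(1-\theta_1^2\cdots\theta_k^2)>0$.

Let $\xi$ have degree $0$. Taking the trace of the block decomposition of $\rho(\xi)$ gives, up to $O(r\|\xi\|)$,
\begin{equation}\label{eq:trS}
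q^{-1}\tr\sS\xi+q\tr\sT\xi=\Tr\rho(\tr\xi).
\end{equation}
Next, write $\sS\xi=(1-e)\rho(\xi)(1-e)$ with $e=v^-v^{-*}=c_n\sum R_aR_{a'}^*\ox e_ae_{a'}^*$, and take the partial trace over $X_n$. The four terms $\rho(\xi)$, $e\rho(\xi)$, $\rho(\xi)e$ and $e\rho(\xi)e=v^-(\sT\xi)v^{-*}$ have partial traces
\[ \rho(\Tr\xi),\qquad\frac{c_nd_n}N\Theta\Phi(\xi),\qquad\frac{c_nd_n}N\tTheta\Phi(\xi),\qquad c_n\Bigl(\Tr\sT\xi-\frac{c_{n-1}d_{n-1}}N\Phi(\sT\xi)\Bigr), \]
where the last one uses \eqref{eq:RR}. Thus, up to $O(r\|\xi\|)$,
\begin{equation}\label{eq:PhiS}
\Phi(\sS\xi)=Nq\,\rho(\tr\xi)+Nq^3\tr\sT\xi-q^2\sigma\Phi(\xi)-q^4\Phi(\sT\xi).
\end{equation}
We apply this to $\xi=\sS^lx[b]$. By \eqref{eq:TSk} and Lemma \ref{lem:local}, up to $O_l(r|b|)$,
\begin{equation}\label{eq:TSx}
\sT\sS^lx[b]=(1-q^{2l})\sS^{l-1}x[b]-q^{2l+2}\sS^lx[\sigma b]-q^{2l+4}\sS^{l+1}x[b].
\end{equation}
As $\tr x[b]=\tr b=O(r|b|)$, induction with \eqref{eq:trS} shows that $\tr\sS^lx[b]=O_l(r|b|)$ for all $l$. Then induction with \eqref{eq:PhiS} proves the formula for $\Phi$, with $\kappa_{-1}=0$ and
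\[ (1-q^{2l+8})\kappa_{l+1}(s)=-q^2(1-q^{2l+4})\,s\,\kappa_l(s)-q^4(1-q^{2l})\kappa_{l-1}(s). \]
At $s=-2$ this gives $|\kappa_{l+1}|\leq2q^2|\kappa_l|+q^4|\kappa_{l-1}|$. Since $2q^2+q^4<1/3$, summing over $l$ gives the last assertion.
\end{proof}

\subsection{Construction of the Wave}

A \emph{wave} is a sequence of operators $\xi_n\colon X_{n-2}\ox X\ox X\to X_n$ over $\cB$. It is determined by its \emph{components} $(\xi v^{++},\xi v^{+-},\xi v^{-+},\xi v^{--})$, which are families of degrees $0,2,2,4$. Define
\[ (\sW\xi)_n=v^{+*}\rho\bigl(\xi_{n-1}(v^+\ox1)\bigr)+v^{-*}\rho\bigl(\xi_{n+1}(v^-\ox1)\bigr). \]
In terms of components,
\begin{equation}\label{eq:W}
\sW(z,z',z'',z''')=(\sS z+\sG z'',\ \sF z+\sT z'',\ \sS z'+\sG z''',\ \sF z'+\sT z''').
\end{equation}
In particular, the wave $\mathbf 1=(1,0,0,0)$ is fixed by $\sW$. The next result provides an almost fixed wave which reproduces the defect modulo the range of $1+\Theta$.

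\begin{prop}\label{prop:wave}
There is a constant $\kappa>0$, depending only on $N$, with the following property. There are a covariant wave $\eta=(z_0,0,z_2,z_4)$ and a covariant $\psi\in M_N(\cB)$ such that $\|\eta\|\leq Cm$, $\|\psi\|\leq C$, and
\[ \|\eta-\sW\eta\|_{\tr}\leq Cm^{-1/2},\qquad\|\Phi(z_0)-\kappa y/r-(1+\Theta)\psi\|\leq\kappa/20 . \]
\end{prop}

\begin{proof}
Take $b_0$ from Lemma \ref{lem:bianchi}, put $b_{-1}=0$, and define
\begin{equation}\label{eq:bk}
(1-q^{2k+2})b_{k+1}=b_k+q^{2k+2}(\sigma b_k+b_{k-1}).
\end{equation}
Then $|b_{k+1}-b_k|\leq Cq^{2k}\max(|b_k|,|b_{k-1}|)$. So $|b_k|\leq C$, and $|b_k-b_\infty|\leq Cq^{2k}$ for some $b_\infty$. With $\phi_k=1-k/m$, set
\[ z_0=\sum_{k<m}\phi_k\sS^kx[b_k],\qquad z_2=q^{-1}\sF z_0,\qquad\zeta=q^{-1}\sF z_2,\qquad z_4=\sum_{k<m}\phi_k\sS^k\zeta . \]
Since $\sF\sS^k\approx(-q\sS)^k\sF$, the families $z_2$ and $\zeta$ are $O(1)$. Hence $\|\eta\|\leq Cm$.

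\emph{Almost invariance.} For bounded $\xi$ we have $\Av\sS^j\xi=\Av\xi+O(j/m)$ and $\sF\Av\xi=O(1/m)$. Expand $\sT z_0$ by \eqref{eq:TSx}. By \eqref{eq:bk}, the coefficient of $\sS^k$ for $k<m$ is $x[\cdot]$ applied to
\[ \phi_kb_k-m^{-1}\bigl((1-q^{2k+2})b_{k+1}+q^{2k+2}b_{k-1}\bigr), \]
and the coefficient of $\sS^m$ is $O(1/m)$. Therefore
\[ \sT z_0=z_0-\Av x[b_\infty]+O(1/m). \]
Now \eqref{eq:suq} gives, one after the other and up to $O(1/m)$,
\begin{align*}
\sS z_0+\sG z_2&=z_0-\sS(\sT z_0-z_0)=z_0+\Av x[b_\infty],\\
\sT z_2&=-\sF\sT z_0=-\sF z_0=-qz_2,\\
\sG\zeta&=(1-\sS\sT)z_2=(1+q\sS)z_2,\\
\sT\zeta&=-\sF\sT z_2=q^2\zeta .
\end{align*}
From the last two lines and \eqref{eq:TSk} we get, again up to $O(1/m)$,
\begin{align*}
\sG z_4&=\sum_{k<m}\phi_k(-q\sS)^k(1+q\sS)z_2=z_2,\\
\sT z_4&=\sum_{k<m}\bigl(\phi_{k+1}(1-q^{2k+2})+\phi_kq^{2k+2}\bigr)\sS^k\zeta=z_4-\Av\zeta .
\end{align*}
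By \eqref{eq:W}, this says that $\sW\eta-\eta=(\Av x[b_\infty],0,0,-\Av\zeta)+O(1/m)$. Lemma \ref{lem:local} gives
\[ \zeta\approx q^{-3/2}\sum_{k<m}\phi_kq^{2k}\sS^k\bigl(\sF x^+[\tTheta b_k]+q^2\sS\sF x^+[b_k]\bigr). \]
So $\Av\zeta=\Av\sF x^+[b']+O(1/m)$ for some $b'$ with $|b'|\leq C$. The first estimate now follows from Lemma \ref{lem:mix}.

\emph{The partial trace.} By \eqref{eq:bk}, $b_k=B_k(\sigma)b_0$ for real polynomials $B_k$. At $s=-2$ the recursion reads
\[ B_{k+1}-B_k=-\frac{q^{2k+2}}{1-q^{2k+2}}(B_k-B_{k-1}),\qquad B_{-1}=0,\quad B_0=1 . \]
The differences alternate in sign and decrease in modulus, so $0\leq B_k(-2)\leq1$. For an integer $k_0$, put $P=\sum_{k\leq k_0}\kappa_kB_k$ and $\kappa=P(-2)$. Then $\kappa\geq\kappa_0/2$ by Lemma \ref{lem:density}.

By Lemma \ref{lem:mix}, the terms of $z_0$ with $k>k_0$ contribute at most $C(0.95^{k_0}+1/m)$ to $\Phi(z_0)$. Fix $k_0$, depending only on $N$, so that this is below $\kappa_0/80$ for small $r$. By Lemma \ref{lem:density}, the other terms contribute $P(\sigma)b_0+O(1/m)$. The polynomial $P-\kappa$ is divisible by $s+2$, and $\sigma+2=(1+\Theta)(1+\tTheta)+O(r)$. So $P(\sigma)b_0=\kappa b_0+(1+\Theta)\psi'+O(r)$ with $\|\psi'\|\leq C$. Since $b_0=y/r-(1+\Theta)y/2r$, we can take $\psi=\psi'-\kappa y/2r$.
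\end{proof}

\section{Deforming the Generators}\label{sec:flow}

\subsection{Noise}

A \emph{kernel} is a tuple $\zeta=(\zeta^\nu)$ in the algebraic tensor product $\cP_t\ox\cP_t$. We use the bimodule structure $a(x\ox x')b=ax\ox x'b$ and the inner product of $(L^2\cP\ox L^2\cP)^{\oplus N^2}$. Let $Z$ be a normalised increment of the Brownian motion after time $t$. Put $(x\ox x')\#Z^\nu=xZ^\nu x'$ and $\zeta\#Z=\sum_\nu\zeta^\nu\#Z^\nu$. We call $\zeta$ \emph{invariant} if $\zeta\#Z\in\cB$. In expressions such as $E(\zeta^*\zeta')$, each kernel stands for its value on $Z$, and $E$ is the conditional expectation onto $\cP_t$. Define
\[ \|\zeta\|_*^2=\sup\bigl\{\langle a\zeta b,\zeta\rangle : a,b\in\cB_+,\ \tau(a)=\tau(b)=1\bigr\}. \]
For a matrix of kernels we take the maximum over the entries. This norm satisfies $\|a\zeta b\|_*\leq\|a\|\|\zeta\|_*\|b\|$ for $a,b\in\cB$. For invariant kernels, $E(\zeta^*\zeta')$ and $E(\zeta'\zeta^*)$ lie in $\cB$ and have norm at most $\|\zeta\|_*\|\zeta'\|_*$.

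For equivariant $x,z\colon K\to X_n$, the \emph{bracket} $[x,z]=\sum_{I,J}x_{IJ}^*\ox z_{IJ}$ is invariant. If $x',z'\colon K'\to X_{n'}$ are also equivariant, then \eqref{eq:schur} gives
\begin{equation}\label{eq:bracket}
\langle a[x,z]b,[x',z']\rangle=\delta_{nn'}\,d_n^{-1}\Tr\bigl(\tau(a\,x^*x')\,\tau(z'^*z\,b)\bigr)\qquad(a,b\in\cB).
\end{equation}
Thus $\|[x,z]\|_*\leq\|x\|\|z\|_{\tr}$ when $\dim K\leq d_n$. Also, $\|\cdot\|_*^2$ is subadditive on sums of brackets with distinct $n$.

To a wave $\xi$ supported in $[n_0-1,2n_0+1]$ we attach the matrix of invariant kernels
\[ H(\xi)_{ab}^\nu=\sum_n\bigl[\Omega_ns_n^\nu,\ \Omega_n\xi_n(1\ox e_a\ox e_b)\bigr]. \]
The $Z^\nu$ transform under $\beta$ like the basis vectors $e_\nu$, so $H(\xi)\#Z$ is covariant if $\xi$ is. The formula $\Theta H=(\ol UH)^tU$ also makes sense for matrices of kernels.

\begin{lem}\label{lem:noise}
We have $\|H(\xi)\|_*^2\leq C\sum_n\|\xi_n\|_{\tr}^2$. Suppose that $\xi$ is covariant and supported in $[n_0,2n_0]$, with $\sum_n\|\xi_n\|^2\leq4$. Then $H=H(\xi)$ satisfies
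\begin{enumerate}[(i)]
\item $\|\Theta H-H(\sW\xi)\|_*\leq Cr$;
\item $E(H^*H)=\sum_nd_{n-2}^{-1}\Tr_{X_{n-2}\ox X}(\xi_n^*\xi_n)+O(r)$;
\item $E(HH^*)=\lambda'1+O(r)$ for a scalar $0\leq\lambda'\leq C$.
\end{enumerate}
\end{lem}

\begin{proof}
The first bound follows from \eqref{eq:bracket}. For (i), let $\zeta\colon X_{n-2}\to X_n$ be an operator over $\cB$. Then
\[ \sum_cU_{ca}^*\,[\Omega_ns_n^\nu,\Omega_n\zeta]\,U_{cd}=\bigl[(\Omega_n\bx U)(s_n^\nu\ox e_a),\ (\Omega_n\bx U)\rho(\zeta)(1\ox e_d)\bigr]. \]
Split the target $X_n\ox X$ by $v^\pm$ and apply Lemma \ref{lem:Omega}(i). Since $[xT,z]=[x,zT^*]$ for scalar $T$, the result is
\[ \sum_\pm\bigl[\Omega_{n\pm1}s^\nu_{n\pm1},\ \Omega_{n\pm1}v^{\pm*}\rho(\zeta)(1\ox e_de_a^*)v^\pm\bigr], \]
up to brackets with targets $X_{n\pm1}$ and $\|\cdot\|_*$-norm $O(r\|\zeta\|)$. Take $\zeta=\xi_n(1\ox e_a\ox e_b)$ and sum over $a$ and $n$. The left side gives $(\Theta H)_{bd}$ and the main terms give $H(\sW\xi)_{bd}$. The errors add in squares.

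For (ii) and (iii), note that $\Omega_n^*\Omega_n=1+O(r)$ by Lemma \ref{lem:Omega}(ii), and that $\sum_\nu s_n^{\nu*}s_n^\nu=d_n/d_{n-2}$. Formula \eqref{eq:bracket} with $a=1$ gives (ii). With $b=1$ it shows that $E(HH^*)$ is within $O(r)$ of a matrix with scalar entries, hence within $O(r)$ of $\tau(E(HH^*))$. By covariance, this last matrix commutes with $O(N)$, so it is a scalar.
\end{proof}

\subsection{Damping the Defect}\label{ssec:control}

We will perturb $w$ by $V\#dZ+\ol{V\#dZ}+\mu\,dt$ with $V=\ol UH$. The It\^o term in the defect is then
\[ \Lambda=E(V^*V)+E(V^t\ol V). \]

\begin{prop}\label{prop:control}
There are an admissible $\mu\in M_N(\cP_t)$ and a matrix $H$ of invariant kernels, with $H\#Z$ covariant, such that
\begin{enumerate}[(i)]
\item $\|H\|_*\leq C$, $\|\mu\|\leq C$, and $\tau(\Tr\Lambda)\geq1/C$;
\item $\|H+\Theta H\|_*\leq Cr$ and $\|\Tr H\|_*\leq r^{1/2}$;
\item $\|\Lambda+w^*\mu+\mu^*w+\gamma y\|\leq\gamma r/10$.
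\end{enumerate}
\end{prop}

\begin{proof}
Choose real numbers $f_n$, supported in $[n_0,2n_0]$, with $\sum f_n^2=1$ and $\sum(f_{n+1}-f_n)^2\leq Cr^2$. A normalised tent function will do. Take $\eta,\psi,\kappa$ from Proposition \ref{prop:wave} and put
\[ \lambda_0=\frac1{Nq^2},\qquad\varepsilon=-\frac{\gamma r}{2\lambda_0\kappa},\qquad\xi_n=(-1)^nf_n(\mathbf 1+\varepsilon\eta)_n,\qquad H=H(\xi). \]
As $\|\varepsilon\eta\|\leq1$, Lemma \ref{lem:noise} applies, and $\|H\|_*\leq C$. Since $\sW\mathbf 1=\mathbf 1$,
\[ (\xi+\sW\xi)_n=(-1)^nf_n\,\varepsilon(\eta-\sW\eta)_n+O\bigl(|f_n-f_{n-1}|+|f_n-f_{n+1}|\bigr). \]
We have $|\varepsilon|m^{-1/2}\leq Cr$, so $\|H+\Theta H\|_*\leq Cr$. The wave $\mathbf 1=(v^{++})^*$ annihilates $1\ox\omega$, so $\|\Tr H\|_*\leq C|\varepsilon|m\leq r^{1/2}$. This proves (ii).

The matrix $\ol U^*\ol U\in M_N(\cB)$ is $1+O(r)$, and $V^t=(\Theta H)U^*$. So (ii) gives
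\[ \Lambda=E(H^*H)+E(HH^*)+O(r). \]
We evaluate this with Lemma \ref{lem:noise}. The partial trace over $X_{n-2}\ox X$ of $\mathbf 1^*\mathbf 1$ is $d_n/N$. That of $\mathbf 1^*\eta$ is $(d_n/N)\Phi(z_0)$, because $v^{-*}v^+=0$ kills the terms with $z_2$ and $z_4$. The term quadratic in $\varepsilon$ is $O(\varepsilon^2m^2)=O(r)$, and $d_n/(Nd_{n-2})=\lambda_0+O(r)$. With $\lambda=\lambda_0+\lambda'$ we get
\[ \Lambda=\lambda+2\lambda_0\varepsilon\sum_nf_n^2\re\Phi\bigl((z_0)_n\bigr)+O(r). \]
In particular $\tau(\Tr\Lambda)\geq1/C$. By Proposition \ref{prop:wave} and the choice of $\varepsilon$,
\[ \bigl\|\Lambda-\lambda+\gamma y-2\lambda_0\varepsilon\re\bigl((1+\Theta)\psi\bigr)\bigr\|\leq\gamma r/20+Cr . \]
Now put $\mu=-\tfrac12\lambda w-\lambda_0\varepsilon\bigl(\ol U\psi+\ol{\ol U\psi}\bigr)$. This matrix is admissible and bounded by $C$, and
\[ w^*\mu+\mu^*w=-\lambda-2\lambda_0\varepsilon\re\bigl((1+\Theta)\psi\bigr)+O(r). \]
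Since $\gamma\to\infty$ as $r\to0$, we obtain (iii).
\end{proof}

\subsection{The Flow}

We use the free stochastic integral and It\^o formula of \cite{BS98}. Our integrands are piecewise of the form $K_t=\sum a_t\zeta b_t$, a finite sum in which the $\zeta$ are fixed invariant kernels and $a_t,b_t\in\cB\cap\cP_t$ are norm continuous. Their integrals therefore lie in $\cB$. This allows us to use the norm $\|\cdot\|_*$ in the Burkholder--Gundy inequality \cite[Theorem 3.2.1]{BS98}.

\begin{lem}\label{lem:BG}
For such integrands, $\bigl\|\int_0^TK_t\#dZ_t\bigr\|\leq4\bigl(\int_0^T\|K_t\|_*^2\,dt\bigr)^{1/2}$.
\end{lem}

\begin{proof}
Let $Y_t=2\re\int_0^tK\#dZ\in\cB$ and $M_{p}(t)=\tau(Y_t^{2p})$. By It\^o's formula,
\[ M_p'=2p\sum_{j=0}^{2p-2}\langle Y^jKY^{2p-2-j},K\rangle\leq2p\|K\|_*^2\sum_{j=0}^{2p-2}\tau(|Y|^j)\,\tau(|Y|^{2p-2-j}). \]
Using $\tau(|Y|^{2i+1})\leq\sqrt{M_iM_{i+1}}$ for the odd terms, we get $M_p'\leq4p\|K\|_*^2\sum_{i<p}M_iM_{p-1-i}$. The even moments of a semicircular element of variance $v(t)=4\int_0^t\|K\|_*^2$ satisfy these relations with equality. By induction on $p$ they dominate the $M_p$, so $\|Y_T\|\leq2\sqrt{v(T)}$. Applying this to $K$ and $iK$ finishes the proof.
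\end{proof}

For an $N\times N$ matrix $x$, we write $\|x\|_2^2=\sum_{i,j}\|x_{ij}\|_2^2$. From here on, square brackets denote commutators.

\begin{thm}\label{thm:deform}
For arbitrarily small $s>0$ there is a trace-preserving embedding $\pi\colon\cM\to\cM*\cZ$ such that $D=\pi(u)-u$ satisfies
\[ \|D\|\leq Cs,\qquad\|D-E_\cM(D)\|_2\geq s/C,\qquad\Bigl\|\sum_{i,j}[D_{ij},u_{ij}]\Bigr\|_2\leq Cs^2 . \]
\end{thm}

\begin{proof}
Take a small $r_0$, and put $r_k=2^{-k}r_0$ and $\gamma_k=\log^2(1/r_k)$. The total time $T=\sum_k2/\gamma_k$ is finite and tends to $0$ with $r_0$. Let $s=\sqrt T$, so that $r_0^{1/2}\leq s$. Divide $[0,T)$ into consecutive stages of length $2/\gamma_k$, and divide stage $k$ into finitely many steps of length at most $r_k^3$.

We construct admissible matrices $w_t\in M_N(\cP_t)$ with $w_0=u$. Their defects $y_t$ will satisfy $\|y_t\|\leq r_k$ during stage $k$, and $\|y_t\|\leq r_k/2$ at its start. At the start of each step in stage $k$, apply Proposition \ref{prop:control} to the current matrix $w$ with $r=r_k$. During that step, keep the resulting $V=\ol UH$ and $\mu$ fixed and let
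\[ dw_t=V\#dZ_t+\ol{V\#dZ_t}+\mu\,dt . \]
This preserves admissibility. Since $u^*\ol U\in M_N(\cB)$, Lemma \ref{lem:BG} applies to the entries of $u^*V=(u^*\ol U)H$. It shows that, as long as the process is defined,
\begin{equation}\label{eq:holder}
\|w_t-w_{t'}\|\leq C|t-t'|^{1/2}.
\end{equation}
In particular $w_t=w+O(r_k^{3/2})$ during the step. It\^o's formula gives
\[ dy_t=(\Lambda+w_t^*\mu+\mu^*w_t)\,dt+2\re(K_t\#dZ_t), \]
where
\[ K_t=w_t^*V+V^tw_t=(w_t^*\ol U)H+(\Theta H)(U^*w_t). \]
The matrices $w_t^*\ol U$ and $U^*w_t$ lie in $M_N(\cB)$ and are $1+O(r_k)$. So $\|K_t\|_*\leq Cr_k$ by Proposition \ref{prop:control}(ii). By part (iii), the drift differs from $-\gamma_ky_t$ by at most $\gamma_kr_k/9$. If the stage starts at time $t_k$, variation of constants and Lemma \ref{lem:BG} give
\[ \|y_t\|\leq\Bigl(\tfrac12e^{-\gamma_k(t-t_k)}+\tfrac19+C\gamma_k^{-1/2}\Bigr)r_k \]
up to the end of the current step. For small $r_0$ this is at most $r_k$, so the next step can be taken. At the end of the stage it is at most $r_k/4=r_{k+1}/2$, so the next stage can begin.

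By \eqref{eq:holder}, $w_t$ converges in norm as $t\to T$ to an admissible matrix $w_T$ with $\|w_T-u\|\leq Cs$. Its defect vanishes, so it is unitary, and $u\mapsto w_T$ defines a $*$-homomorphism $\pi$ on the Hopf $*$-algebra. The matrix $\pi(u^{(n)})$ is equivariant, so its entries have trace zero for $n\geq1$. Thus $\pi$ preserves the trace and extends to $\cM$.

The drift contributes $O(s^2)$ to $D$. The martingale part has zero expectation onto $\cM$, and its squared $2$-norm is $\int_0^T\tau(\Tr\Lambda)\,dt\geq s^2/C$. This gives the second estimate. For the third, note that at each step
\[ \sum_{i,j}[V_{ij},w_{ij}]=\Tr(V^tw)-\Tr(w^*V) \]
differs from $-2\Tr H$ by $O(r_k)$ in $\|\cdot\|_*$. Its $L^2$-norm is therefore $O(r_0^{1/2})=O(s)$. Replacing $w$ by $u$ changes it by $O(s)$ in $L^2$. The conjugate part of the noise contributes minus the adjoint of this term. The It\^o isometry now gives the bound $Cs\sqrt T=Cs^2$.
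\end{proof}

\section{Main Result}\label{sec:MR}

Let $\cM_0$ be the fixed point algebra of the automorphism $u\mapsto-u$ of $\cM$. It is the factor $L^\infty(\Aut^+(M_N))$ of the quantum automorphism group of $M_N(\C)$ \cite{B99,BEHY}. The sign of $\chi$ is an odd self-adjoint unitary, so $\cM=\cM_0\rtimes\mathbb Z_2$. The algebra $\cM_0$ is Connes embeddable by \cite[Theorem B]{BEHY}, and hence so is $\cM\subset M_2(\cM_0)$. For $N\geq4$ this goes back to \cite{BCV17}.

\begin{prop}\label{prop:positive}
We have $h(\LFO_N)>0$.
\end{prop}

\begin{proof}
Take $D$ from Theorem \ref{thm:deform}, with $s$ small. Write its second estimate as $\|D-E_\cM(D)\|_2\geq4cs$, where $c>0$ depends only on $N$. Choose tuples $A=(A_{ij})$ of self-adjoint $k\times k$ contractions which converge in law to $(u_{ij})$ as $k\to\infty$. Let $S=(S_1,S_2,\dots)$ be independent GUE matrices. By asymptotic freeness \cite{V98}, the law of $(A,S)$ converges in probability to that of $u$ together with a free semicircular family generating $\cZ$.

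Given $\delta>0$, approximate $D$ within $\delta$ in $2$-norm by self-adjoint polynomials in $u$ and this family. Evaluate them at $A$ and the $S_i$, truncating the $S_i$ to $[-3,3]$ and the outputs to $[-\|D\|,\|D\|]$ by functional calculus. This gives a tuple $f_\delta(S)$ of matrices of norm at most $Cs$. It depends on finitely many $S_i$ and is Lipschitz for the $2$-norm, uniformly in $k$. It converges jointly with $(A,S)$ to a tuple $D_\delta$ with $\|D_\delta-D\|_2\leq\delta$. Put $f=f_{s^2}$.

\emph{Step 1: $f(S)$ is spread out.} If $S'$ is an independent copy of $S$, then freeness gives
\[ \tfrac12\,\mathbb E\|f(S)-f(S')\|_2^2\longrightarrow\|D_{s^2}-E_\cM(D_{s^2})\|_2^2\geq(3cs)^2 . \]
The left side is a lower bound for $\mathbb E\|f(S)-Y\|_2^2$ for every deterministic tuple $Y$. Apply Gaussian concentration to the Lipschitz function $\|f(S)-Y\|_2$. It yields $c_1>0$, depending on $f$, such that for all large $k$ and all $Y$
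\begin{equation}\label{eq:spread}
\mathbb P\bigl(\|f(S)-Y\|_2\leq cs\bigr)\leq e^{-c_1k^2}.
\end{equation}

\emph{Step 2: few unitaries almost commute with $A$.} The eigenvalue distribution of the positive operator $\sum\mathrm{ad}(A_{ij})^2$ on $L^2(M_k(\C))$ converges to the law of $2N-2\sum u_{ij}\ox u_{ij}^{\mathrm{op}}$. The antipode identifies the last sum with $\Delta(\chi)$, which has norm $2$. Since $2N-4\geq2$, the spectral subspace for $[0,1]$ has dimension $o(k^2)$. A unitary $W$ with $\|[W,A]\|_2\leq Cs$ lies within $Cs$ of the unit ball of this subspace. So these unitaries can be divided into $e^{o(k^2)}$ sets of diameter $O(s)$ in the $2$-norm.

\emph{Step 3: counting.} Let $\mathcal O$ be any neighbourhood of the law of $u$, and take $R=3$. The tuple $u+D$ has the same law as $u$. So if $\delta\leq s^2$ is small enough, the event $\mathcal G$ that
\[ A+f_\delta(S)\in\Gamma_k(\mathcal O),\qquad\|f_\delta(S)-f(S)\|_2\leq3s^2,\qquad\Bigl\|\sum[f(S)_{ij},A_{ij}]\Bigr\|_2\leq Cs^2 \]
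has probability tending to $1$. Let $K=K_{s^2}(\Gamma_k(\mathcal O))$. We can divide $\mathcal G$ into $K$ classes, in each of which the tuples $A+f(S)$ are unitarily conjugate up to $8s^2$. Fix a class and an element $S^0$ of it. For $S$ in this class, choose a unitary $W_S$ with
\[ \|W_S(A+f(S^0))W_S^*-(A+f(S))\|_2\leq8s^2 . \]
Then $\|[W_S,A]\|_2\leq Cs$. By Step 2, the class splits into $e^{o(k^2)}$ pieces on which $\|W_S-W_{S'}\|_2\leq Cs$.

Let $S,S'$ lie in the same piece, and put $W=W_{S'}W_S^*$ and $Y=f(S')-f(S)$. Then $\|W-1\|_2\leq Cs$ and $\|W(A+f(S))-(A+f(S'))W\|_2\leq16s^2$. The entries of $f$ have operator norm at most $Cs$, so it follows that
\[ \|Y-[W-1,A]\|_2\leq Cs^2 . \]
Taking the inner product with $Y$ gives
\[ \|Y\|_2^2\leq\|W-1\|_2\,\Bigl\|\sum[Y_{ij},A_{ij}]\Bigr\|_2+Cs^2\|Y\|_2\leq Cs^3 . \]
The constant $C$ does not depend on $s$, so we may assume from the outset that $Cs^3\leq(cs)^2$. Then each piece lies in an event of the form \eqref{eq:spread}. Hence $\mathbb P(\mathcal G)\leq Ke^{o(k^2)}e^{-c_1k^2}$. Neither $s$ nor $c_1$ depends on $\mathcal O$, and we conclude that $h(\cM)\geq c_1>0$.
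\end{proof}

\begin{thm}\label{thm:MR}
Let $N\geq3$, and let $Q\in\mathrm{GL}_N(\C)$ be such that $Q\ol Q\in\C I_N$ and $\FO(Q)$ is unimodular. Then $0<h(\LFO(Q))<\infty$.
\end{thm}

\begin{proof}
For $\FO_N$, positivity is Proposition \ref{prop:positive}, and finiteness is the main theorem of \cite{BV18} together with (H1). Lemma \ref{lem:cross} then gives $0<h(\cM_0)<\infty$.

The only other case is $\FO^J_N$. It is a graded twist of $\FO_N$ \cite{BNY16}, so the two have the same even Hopf $*$-subalgebra. As before, the sign of the character shows that $\LFO^J_N$ is a crossed product of $\cM_0$ by $\mathbb Z_2$. So Lemma \ref{lem:cross} applies once more. In this case finiteness is also the main theorem of \cite{E20}.
\end{proof}

\begin{cor}\label{cor:MR}
Let $N\geq3$. Let $\cN$ be either $\LFO(Q)$ with $Q$ as in Theorem \ref{thm:MR}, or $L^\infty(\Aut^+(B))$ for a C$^*$-algebra $B$ of dimension $N^2$ with its Plancherel trace. The second case includes $L^\infty(S^+_{N^2})$. Then $0<h(\cN)<\infty$, the amplifications $\cN^t$ are pairwise non-isomorphic, and $t\mapsto h(\cN^t)$ is a bijection of $(0,\infty)$. In particular, $\cN$ has trivial fundamental group.
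\end{cor}

\begin{proof}
By \cite[Theorems A and D]{BEHY}, each $L^\infty(\Aut^+(B))$ is a II$_1$ factor, and two crossed products by a finite abelian group turn it into a matrix algebra over $L^\infty(S^+_{N^2})$. Apply Lemma \ref{lem:cross} first to $B=M_N(\C)$, which gives $\cM_0$, and then to a general $B$. This shows that $0<h(\cN)<\infty$ in all cases. The remaining assertions follow from (H2), as observed in \cite[Corollary 1.4]{HJKE}.
\end{proof}

\end{document}
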